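# The Sard conjecture fails in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a Carnot group of rank 4, step 5 and dimension 15 in which the endpoints of singular horizontal curves from the identity fill an open set. We also give a polynomial distribution on $\mathbb R^6$ whose endpoint map has no regular value. The singular curves are obtained by choosing a root of a polynomial infinitely many times along a spiral.

## 1. Introduction

Let $\Delta$ be a bracket-generating distribution on a connected manifold $M$, and let $o\in M$. The *endpoint map* sends a horizontal $H^1$ curve $\gamma:[0,1]\to M$ with $\gamma(0)=o$ to $\gamma(1)$. Its critical points are the *singular curves*, and its critical values form the *abnormal set* $\mathrm{Abn}(o)$. The Sard conjecture asserts that $\mathrm{Abn}(o)$ has measure zero; see [13, §10.2] and [1, Problem III].

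Its basic case is that of Carnot groups, the infinitesimal models of sub-Riemannian geometry. These are the simply connected nilpotent Lie groups whose Lie algebra is graded and generated by the first layer, which defines $\Delta$ by left translation.

### Previous results

The conjecture holds in Carnot groups of step 2 (Le Donne, Montgomery, Ottazzi, Pansu and Vittone [10]), in rank 2 and step 4, in rank 3 and step 3 ([10], Boarotto and Vittone [5]), and in filiform groups [4]. There are further positive results for rank-two metabelian groups [9] and for restricted classes of controls [11]. Outside groups, it holds in a strong form for analytic distributions in dimension 3 [2]. It also holds for rank 3 in dimension 4 and for generic distributions of corank one [3].

In September 2026, Lerario, Rizzi and Tiberio [12] disproved the conjecture in the $C^\infty$ category. They realized Kupka's infinite-dimensional counterexample [8] inside a rank-two distribution on $\mathbb R^4$, obtaining an endpoint map with no regular values. Wang and Zelenko [15] then gave an equiregular counterexample, using bump functions at infinitely many scales. To my knowledge, the conjecture remained open for real-analytic distributions, and in particular for Carnot groups.

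### New results

We disprove both cases. Use coordinates $q=(x,v,z,\xi)$ on $E=\mathbb R^4$, and put
$$a=\frac{z^3}{3}-\frac{xz^2}{2}.$$
Let $\theta_1,\dots,\theta_{11}$ be the following 1-forms. The degree of a form counts the differential.

| degree | forms |
|---|---|
| 2 | $x\,dv,\quad z\,dv,\quad \xi\,dv,\quad \xi\,dx$ |
| 3 | $z^2dv,\quad xz\,dv,\quad \xi v\,(dv+2\,dx),\quad \xi x\,dx$ |
| 4 | $a\,dv,\quad \xi x^2dx$ |
| 5 | $\xi x^3dx$ |

**Theorem A.** *The distribution $\bigcap_i\ker(dy_i-\theta_i)$ on $E\times\mathbb R^{11}$ is the horizontal distribution of a metabelian Carnot group $\mathbb G$ with identity $0$ and layers of dimensions $4,4,4,2,1$. Its abnormal set $\mathrm{Abn}(0)$ has nonempty interior.*

**Theorem B.** *There is a bracket-generating distribution of rank $4$ on $\mathbb R^6$, spanned by polynomial vector fields, with $\mathrm{Abn}(0)=\mathbb R^6$.*

Theorem B answers, in the analytic category, Agrachev's question whether the singular curves from one point can fill the whole manifold.

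### The idea

Parusiński and Rainer [14] proved that every continuous choice of a root along a smooth curve of monic polynomials is absolutely continuous, however often the curve meets the discriminant. Their key idea is to blow up until each root, after centering, is a sum of bounded terms multiplied by *strictly positive* powers of exceptional divisors. The positive powers absorb the wild behaviour upstairs.

We use continuous choices of roots to manufacture singular curves, and similar positive powers appear. For the curves we construct, $(x,v)$ moves along a spiral trajectory of a focus, and $z$ is a root of $Z^2-xZ$. In the polar blow-up of the focus, the roots are $0$ and $r\cos\varphi$. The trajectory winds forever around the exceptional circle, and each half-turn offers a free choice of root. The factor $r$ makes the resulting curves rectifiable.

To leading order, each choice moves the endpoint by positive powers of $r$, with one logarithmic factor. These rates are all different, so the choices act as the digits of a vector. Our polynomials split explicitly, so we prove the required estimates directly and do not invoke the theorem of [14].

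Filling an open set by infinitely many discrete choices is the principle of [8] and [12]. Concatenations of trajectories as singular curves appear in [5], and spirals as singular curves in Hakavuori [7]. Here a polynomial system generates the infinitely many scales by itself. For Theorem A we must also overcome the conservation laws that come from the symmetries of a group, which are used in [10] to prove the Sard property.

## 2. Distributions defined by polynomial forms

In this section $\theta_1,\dots,\theta_N$ are any polynomial 1-forms on $E$ such that $d\theta_1,\dots,d\theta_N$ are linearly independent over $\mathbb R$. On $M=E\times\mathbb R^N$, the distribution $\Delta=\bigcap_i\ker(dy_i-\theta_i)$ is spanned by
$$X_j=\partial_j+\sum_i\theta_i(\partial_j)\,\partial_{y_i},\qquad j=1,\dots,4 .$$
Horizontal curves from $0$ correspond to curves $\gamma$ in $E$ with $\gamma(0)=0$, and
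$$\mathrm{End}(\gamma)=\Big(\gamma(1),\int_\gamma\theta_1,\dots,\int_\gamma\theta_N\Big).$$

Call a Lipschitz curve $\gamma$ in $E$ *characteristic* for a 1-form $\theta$ if $d\theta(\dot\gamma,\cdot)=0$ almost everywhere. This property is preserved by reversal and concatenation. It is also preserved by infinite concatenation of finite total length: parametrize with constant speed and add the limit point.

**Lemma 1.**

(a) *$\Delta$ is bracket generating.*

(b) *If $\gamma(0)=0$ and $\gamma$ is characteristic for $\theta=\sum p_i\theta_i$ with $p\ne0$, then $\gamma$ is a critical point of $\mathrm{End}$.*

(c) *Suppose that the $\theta_i$ are homogeneous and that the span of the $d\theta_i$ is translation invariant. Then $(M,\Delta)$ is a metabelian Carnot group with identity $0$. For $l\geq2$, the dimension of its $l$-th layer is the number of $\theta_i$ of degree $l$.*

*Proof.* We have $[X_j,X_k]=\sum_i d\theta_i(\partial_j,\partial_k)\partial_{y_i}$, and further brackets with the $X_l$ differentiate the coefficients. So the Lie algebra $\mathfrak g$ generated by the $X_j$ is spanned by the $X_j$ and the commuting fields
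$$V_L=\sum_i L(d\theta_i)\,\partial_{y_i}.$$
Here $L$ runs over the constant-coefficient linear differential operators from 2-forms to functions.

(a) If $\sum p_i\,dy_i$ annihilates every $V_L$ at a point, then $\sum p_i\,d\theta_i$ has zero Taylor series there. Hence $p=0$.

(b) For a variation $\delta$ of $\gamma$ with $\delta(0)=0$, the variation of $\int_\gamma\theta$ is
$$\theta(\delta(1))+\int_0^1d\theta(\delta,\dot\gamma)\,dt=\theta(\delta(1)).$$
So the nonzero covector $\sum p_i(dy_i-\theta_i)$ annihilates the image of $d_\gamma\mathrm{End}$.

(c) If $V_L$ vanishes at one point, translation invariance shows that it vanishes everywhere. Together with (a), this shows that evaluation $\mathfrak g\to T_mM$ is an isomorphism at every $m\in M$.

Give $q$ weight $1$ and $y_i$ weight $\deg\theta_i$. The $X_j$ are then homogeneous of degree $-1$. Thus $\mathfrak g$ is graded by bracket length, and evaluation at $0$ gives the dimensions of the layers.

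Every field in $\mathfrak g$ is complete, since its $E$-component is constant and its other components depend only on $q$. So $\mathfrak g$ integrates to a transitive right action of the simply connected group, with discrete stabilizers. Since $M$ is simply connected, the orbit map of $0$ is a diffeomorphism. It identifies the $X_j$ with left-invariant fields. ∎

## 3. Expanding a vector in integer digits

The next lemma is a variant of the covering argument familiar from radix expansions and blenders [6].

**Lemma 2.** *Let $\Lambda\in GL_s(\mathbb R)$ have spectral radius less than $1$. Let $u$ be cyclic for $\Lambda$, meaning that $u,\Lambda u,\dots,\Lambda^{s-1}u$ is a basis. Let $(u_k)_{k\ge k_0}$ satisfy $\Lambda^{-k}u_k\to u$. Then every $y\in\mathbb R^s$ equals $\sum_{k\geq k_0} n_ku_k$ for some bounded sequence of integers $n_k$.*

*Proof.* Let $B_m$ be the matrix with columns $\Lambda^{-ms}u_{ms+i}$, $0\le i<s$. It converges to an invertible matrix. So there are $R$ and $m_0\geq k_0/s$ such that, for $m\ge m_0$, we have $\|B_m^{-1}\|\le R$ and every point lies within $R$ of the lattice $B_m\mathbb Z^s$.

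Put $r_{m_0}=\Lambda^{-m_0s}y$. Inductively choose $N_m\in\mathbb Z^s$ with $|r_m-B_mN_m|\le R$, and put $r_{m+1}=\Lambda^{-s}(r_m-B_mN_m)$. The sequences $r_m$ and $N_m$ are bounded, and
$$y=\sum_{m_0\le m<l}\Lambda^{ms}B_mN_m+\Lambda^{ls}r_l .$$
The last term tends to $0$. Take the entries of the $N_m$ as the digits, and put $n_k=0$ for $k<m_0s$. ∎

## 4. Choosing roots along a spiral

Fix a polynomial
$$g(x)=c_1x+c_2x^2+c_3x^3,\qquad c_1=1+\omega^2,\quad\omega>0 .$$
Fix also a polynomial $b(x,z)$ such that $b(x,0)=0$ and $z(z-x)$ divides $b_z$. Put
$$\beta=v\,dv+(g(x)+2v)\,dx,\qquad \theta=\xi\beta+b\,dv .$$
Then
$$d\theta=d\xi\wedge\beta+(b_x-2\xi)\,dx\wedge dv+b_z\,dz\wedge dv. \tag{1}$$

Consider the damped oscillator
$$\dot x=v,\qquad \dot v=-g(x)-2v. \tag{2}$$
Along its solutions, $\beta(\dot q)=0$ and $(dx\wedge dv)(\dot q,\cdot)=\beta$. By (1), a curve is therefore characteristic for $\theta$ if $(x,v)$ solves (2) and
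$$b_z(x,z)=0,\qquad \dot\xi=2\xi-b_x(x,z). \tag{3}$$

Call $(x_0,v_0)$ *attracted* if it is nonzero and its forward trajectory under (2) tends to $0$. Along such a trajectory, $w=v+(1+i\omega)x$ never vanishes and satisfies
$$\dot w=(-1+i\omega)w-c_2x^2-c_3x^3,\qquad\text{so}\qquad \tfrac{d}{dt}\log w=-1+i\omega+O(|w|).$$
Hence $|w|$ decays exponentially, and so $\log w-(-1+i\omega)t$ converges. It follows that $w=Be^{(-1+i\omega)t}(1+O(e^{-t}))$ with $B\neq0$.

Shift time so that $B>0$, and let $\sigma$ be the time at which the trajectory is at $(x_0,v_0)$. With $A=B/\omega>0$,
$$x=Ae^{-t}\big(\sin\omega t+O(e^{-t})\big),\qquad v=Ae^{-t}\big(\omega\cos\omega t-\sin\omega t+O(e^{-t})\big). \tag{4}$$
Put $\rho=e^{-\pi/\omega}$ and $\lambda=-\rho$. For $k$ at least some $k_0$, the function $x$ has an increasing sequence of zeros
$$t_k=k\pi/\omega+O(\rho^k),\qquad t_k>\sigma.$$
Let $I_k=[t_k,t_{k+1}]$. If $g$ is linear, all these error terms vanish.

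Finally, put $\phi(x)=b(x,x)$ and $\nu(t)=e^{-2t}\phi'(x(t))$. The assumptions on $b$ imply that $x^3$ divides $\phi$, so $\nu=O(e^{-4t})$.

**Lemma 3.** *Let $(x_0,v_0)$ be attracted, and let $(n_k)_{k\ge k_0}$ be a bounded sequence of integers. Put*
$$\xi_0=e^{2\sigma}\sum_k n_k\int_{I_k}\nu\,dt. \tag{5}$$
*There is a curve $\gamma$ from $(x_0,v_0,0,\xi_0)$ to $0$ that is characteristic for $\theta$, satisfies $\beta(\dot\gamma)=0$, and has*
$$\int_\gamma f(x,z)\,dv=\sum_k n_k\int_{I_k}f(x,x)\,\dot v\,dt, \tag{6}$$
$$\int_\gamma\xi x^j\,dx=\sum_k n_k\int_{I_k}\big(H_j-H_j(\sigma)\big)\,\nu\,dt. \tag{7}$$
*Here $f$ is any polynomial with $f(x,0)=0$, and $H_j(t)$ is any primitive of $e^{2t}x^jv$, for $j\ge0$.*

*Proof.* Write $\xi=e^{2t}\zeta$. We have $b_x(x,0)=0$ and $b_x(x,x)=\phi'(x)$. So (3) gives two kinds of characteristic arcs over the trajectory:

- arcs with $z=0$, on which $\zeta$ is constant;
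- arcs with $z=x$, on which $\dot\zeta=-\nu$.

The two roots agree at each $t_k$, so we may change root there.

The *$k$-th circuit* runs forward over $I_k$ with $z=x$ and then backward with $z=0$. It returns to the same $(x,v,z)$ and changes $\zeta$ by $-\int_{I_k}\nu$, whatever the initial value of $\zeta$. The inverse circuit uses the two roots in the other order and has the opposite effect.

Start at time $\sigma$ with $\xi=\xi_0$, and move forward with $z=0$. On first reaching $t_k$, perform the $k$-th circuit $n_k$ times, using the inverse circuit if $n_k<0$. Then proceed to $t_{k+1}$ with $z=0$. Call this *stage $k$*.

At the start of stage $k$ we have $\zeta=\sum_{l\ge k}n_l\int_{I_l}\nu$. Thus $\zeta=O(\rho^{4k})$ throughout the stage. Consequently $\xi$ and $\dot\xi$ are $O(\rho^{2k})$, while $x,v,z$ and their derivatives are $O(\rho^k)$. The stage consists of $2|n_k|+1$ arcs, so its length is $O(\rho^k)$. The whole curve therefore has finite length and ends at $0$.

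Only the arcs with $z=x$ contribute to $\int f\,dv$, which gives (6). For (7), write $\xi x^jdx=\zeta\,dH_j=\zeta\,d\big(H_j-H_j(\sigma)\big)$ and integrate by parts up to the start of stage $k$. The initial boundary term is zero. The final one tends to zero, because $H_j=O(e^t)$ and $\zeta=O(e^{-4t})$. ∎

## 5. Proof of Theorem B

In this section take $g=2x$, so that $\omega=1$. Define
$$b_1=x\int_0^z s(s-x)(s-x^2)\,ds,\qquad b_2=-x\int_0^z s(s-x)\,ds,$$
$$\alpha_1=\xi\beta+b_1\,dv,\qquad \alpha_2=b_2\,dv .$$
The forms $d\alpha_1,d\alpha_2$ are independent. By Lemma 1(a), the distribution $\ker(dy_1-\alpha_1)\cap\ker(dy_2-\alpha_2)$ on $E\times\mathbb R^2$ is bracket generating.

For $p\in\mathbb R$, the form $\theta=\alpha_1+p\alpha_2$ is as in Section 4, with $b=b_1+pb_2$. We have
$$b_z=xz(z-x)(z-x^2-p),\qquad b_1(x,x)=-\frac{x^5}{12}+\frac{x^6}6,\qquad b_2(x,x)=\frac{x^4}6 .$$

**Claim.** *For every $p$, each point $(x_0,v_0,0,\xi_0)$ with $(x_0,v_0)\ne0$ can be joined to $0$ by a characteristic curve of $\theta$ with prescribed $\int\alpha_1$ and $\int\alpha_2$.*

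Here $x=Ae^{-t}\sin t$ and $v^2-x\dot v=A^2e^{-2t}$. Put
$$J_j=\int_0^\pi x^j\dot v\,dt=-j\int_0^\pi x^{j-1}v^2\,dt\neq0 .$$
Since $x(t+\pi)=\lambda x(t)$, we get
$$\int_{I_k}x^j\dot v\,dt=\lambda^{(j+1)k}J_j,\qquad A^2\int_{I_k}e^{-2t}\,jx^{j-1}\,dt=-(j+1)\lambda^{(j+1)k}J_j .$$
Let $(e_4,e_5,e_6)=(\frac16,-\frac1{12},\frac16)$ and $S_j=e_jJ_j\sum_kn_k\lambda^{(j+1)k}$. By Lemma 2 with $\Lambda=\mathrm{diag}(\lambda^5,\lambda^6,\lambda^7)$, the vector $(S_4,S_5,S_6)$ can be chosen arbitrarily. By Lemma 3,
$$\int_\gamma\alpha_2=S_4,\qquad \int_\gamma\alpha_1=S_5+S_6,\qquad \xi_0=-e^{2\sigma}A^{-2}\,(5pS_4+6S_5+7S_6).$$
This linear system is invertible, which proves the claim.

Now let $(q,y)\in E\times\mathbb R^2$, with $q=(x,v,z,\xi)$.

Suppose first that $(x,v)\ne0$, and choose $p=z-x^2$. Starting from $q$, follow (2) and (3) on the root $z=x^2+p$ until $x=0$. There $b_z$ vanishes for all $z$, so $\partial_z\in\ker d\theta$ by (1), and we may slide to $z=0$. Continue to the origin by the claim, choosing the integrals so that their totals are $-y$. The reversed curve is singular by Lemma 1(b), and it has endpoint $(q,y)$.

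Suppose now that $x=v=0$, and take $p=0$. By the first case, we can go from $0$ to $(1,0,1,0)$ with integrals $y$ and return with integrals $0$. Then follow the segment from $0$ to $q$. It is characteristic, because $\beta$ and $b_z$ vanish on $\{x=v=0\}$, and it adds nothing to the integrals. ∎

## 6. Prescribing five integrals

From now on take $b=\kappa a$ with $\kappa\ne0$. Then
$$\theta=\xi\beta+\kappa a\,dv,\qquad b_z=\kappa z(z-x),\qquad \nu=-\frac\kappa2\,\psi,\quad\text{where }\psi=e^{-2t}x^2 .$$
Call the five forms $z\,dv$ and $\xi x^jdx$, $0\le j\le 3$, the *free forms*.

**Proposition 4.** *Let $\omega>19$, let $(x_0,v_0)$ be attracted, and let $\xi_0\in\mathbb R$. Then $(x_0,v_0,0,\xi_0)$ can be joined to $0$ by a characteristic curve of $\theta$ on which the free forms have arbitrarily prescribed integrals.*

*Proof.* Note that $\int_{I_k}x\dot v\,dt=-\int_{I_k}v^2dt$. By (5)–(7), the six quantities to be prescribed are an invertible linear function of $\sum n_ku_k$, where
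$$u_k=\int_{I_k}\big(v^2,\ H_0\psi,\ \psi,\ H_1\psi,\ H_2\psi,\ H_3\psi\big)\,dt\in\mathbb R^6 .$$
It suffices to verify the hypothesis of Lemma 2 for one choice of the primitives $H_j$.

By (4), there are constants $C,C'>0$ such that
$$\int_{I_k}v^2dt=\lambda^{2k}(C+o(1)),\qquad \int_{I_k}\psi\,dt=\lambda^{4k}\big(C'+O(\rho^k)\big). \tag{8}$$
Integration by parts and (4) give
$$(j+1)H_j=e^{2t}x^{j+1}-2\int e^{2t}x^{j+1}dt,\qquad e^{2t}x^{j+1}=A^{j+1}e^{(1-j)t}\sin^{j+1}\omega t+O(e^{-jt}). \tag{9}$$

*The cases $j=0,2,3$.* Write $\sin^{j+1}\omega t=\sum_m f_me^{im\omega t}$. Here $m\equiv j+1 \pmod 2$, $\sum|f_m|=1$ and $f_0\geq0$. The error term in (9) has a primitive that is $o(e^{(1-j)t})$. So we can choose $H_j$ with
$$(j+1)H_j=A^{j+1}e^{(1-j)t}\big(\eta_j(t)+o(1)\big),\qquad \eta_j=\sin^{j+1}\omega t-2\sum_m\frac{f_m\,e^{im\omega t}}{1-j+im\omega}.$$
Since $\eta_j(t+\pi/\omega)=(-1)^{j+1}\eta_j(t)$, it follows that
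$$\int_{I_k}H_j\psi\,dt=\lambda^{(j+3)k}\big(C_j+o(1)\big), \tag{10}$$
where $C_j$ is a positive multiple of
$$\int_0^\pi e^{-(j+3)s/\omega}\,\eta_j(s/\omega)\sin^2s\,ds .$$
The term $m=0$ occurs only for $j=3$, and there it contributes positively to $\eta_j$. Hence $\eta_j\ge\sin^{j+1}\omega t-2/\omega$. As $\omega>19>6\pi$, the last integral is at least
$$e^{-6\pi/\omega}\int_0^\pi\sin^6s\,ds-\frac\pi\omega\ \geq\ \pi\Big(\frac5{16e}-\frac1{19}\Big)>0 .$$
Thus $C_0,C_2,C_3>0$.

*The case $j=1$.* By (9), we can choose $H_1=\frac{A^2}2(-t+\eta_1(t))+O(e^{-t})$, with $\eta_1$ of period $\pi/\omega$. Put $\mu=-\pi A^2/(2\omega)\neq0$. Then, for some constant $C_1$,
$$\int_{I_k}H_1\psi\,dt=\lambda^{4k}\big(k\mu C'+C_1+O(k\rho^k)\big). \tag{11}$$

Together, (8), (10) and (11) say that $\Lambda^{-k}u_k\to u$, where
$$\Lambda=\mathrm{diag}\left(\lambda^2,\ \lambda^3,\ \lambda^4\begin{pmatrix}1&0\\ \mu&1\end{pmatrix},\ \lambda^5,\ \lambda^6\right),\qquad u=(C,C_0,C',C_1,C_2,C_3).$$
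The five blocks have distinct eigenvalues. The component of $u$ in each block is cyclic for that block, because $C,C_0,\mu C',C_2,C_3\ne0$. So $u$ is cyclic, and Lemma 2 applies. ∎

## 7. Proof of Theorem A

### The group

Let $W$ be the span of the eleven forms in the table and of all exact polynomial 1-forms. The differentials of the eleven forms are linearly independent, by inspection in each degree.

The space $W$ is closed under partial differentiation of coefficients. The only cases that are not immediate are
$$a_z=z^2-xz,\qquad a_x=-\tfrac12z^2,\qquad v\,(dv+2\,dx)=d\big(\tfrac12v^2+2xv\big)-2x\,dv .$$
By Taylor's formula, $W$ is invariant under the translations $T_h(q)=q+h$. Lemma 1(c) now gives the first assertion of Theorem A. Note that $\theta=\xi\beta+\kappa a\,dv$ lies in $W$ and is not closed, for all $g$ and $\kappa$.

### Formal paths

A *formal path* is a triple $\mathbf Y=(q^-,q^+,Y)$, where $q^\pm\in E$ and $Y:W\to\mathbb R$ is linear with
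$$Y(df)=[f]:=f(q^+)-f(q^-)$$
for every polynomial $f$. Formal paths form a space $\mathcal F\cong\mathbb R^{19}$, with coordinates $q^-$, $q^+$ and $Y(\theta_i)$. We identify $\mathbb G$ with the slice $q^-=0$.

A Lipschitz curve defines a formal path by integration. Translating the curve by $h\in E$ corresponds to the diffeomorphism
$$\tau_h\mathbf Y=(q^-+h,\ q^++h,\ Y\circ T_h^*)$$
of $\mathcal F$.

Let $\mathcal S\subset\mathcal F$ be the set of formal paths of curves that are characteristic for some non-closed form in $W$. Since $W$ is translation invariant, so is $\mathcal S$. By Lemma 1(b), $\mathcal S\cap\mathbb G\subset\mathrm{Abn}(0)$. Any interior point of $\mathcal S$ can be translated into the slice $\mathbb G$. **So it suffices to show that $\mathcal S$ has an interior point in $\mathcal F$.**

### Eight equations

Consider the following equations in $(\mathbf Y,g,\kappa)$. Line (F7) contains two of them.
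$$
\begin{aligned}
&\text{(F1)}&& Y(\beta)=0,\\
&\text{(F2)}&& Y(\xi\,dv+2\xi\,dx)=[\xi v+\kappa a],\\
&\text{(F3)}&& Y(\xi\beta)=0,\\
&\text{(F4)}&& Y(\xi g'\,dx)=\tfrac\kappa2\,Y(z^2dv),\\
&\text{(F5)}&& Y\big((z^2-xz)\,dv\big)=0,\\
&\text{(F6)}&& Y\big(\xi(xg'-g)\,dx\big)+4\kappa\,Y(a\,dv)=[v(\xi v+\kappa a)],\\
&\text{(F7)}&& g(x^\pm)+2v^\pm=0 .
\end{aligned}
$$
Fix $q^\pm$, $g$, $\kappa\ne0$, and the values of $Y$ on the five free forms. Then (F1)–(F6) have exactly one solution $Y$. Indeed, they determine in turn its values on the six remaining forms
$$x\,dv,\qquad \xi\,dv,\qquad \xi v(dv+2\,dx),\qquad z^2dv,\qquad xz\,dv,\qquad a\,dv .$$

**Lemma 5.** *Suppose that $(\mathbf Y,g,\kappa)$ satisfies (F1)–(F7). Suppose also that $c_1>1+19^2$, $\kappa\ne0$, $v^\pm\ne0$, and that both points $(x^\pm,v^\pm)$ are attracted. Then $\mathbf Y\in\mathcal S$.*

*Proof.* By (F7), $\beta=v\,dv$ at $(x^\pm,v^\pm)$. For a curve with $(x,v)$ fixed at either of these points, (1) gives
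$$d\theta(\dot q,\cdot)=(v\dot\xi+\kappa a_z\dot z)\,dv .$$
Since $v^\pm\neq0$, we can move from $q^\pm$ to a point with $z=0$ while keeping $x$, $v$ and $\xi v+\kappa a$ constant. This arc is characteristic, and the free forms vanish on it.

By Proposition 4, we can therefore join $q^-$ to $0$ by a characteristic curve whose free integrals are those of $Y$. Likewise, we can join $q^+$ to $0$ with all free integrals zero. Concatenating the first curve with the reverse of the second gives a characteristic curve $\gamma$ from $q^-$ to $q^+$, with the same free integrals as $Y$.

For any vector field $K$, Cartan's formula and $d\theta(\dot\gamma,\cdot)=0$ give
$$\int_\gamma\mathcal L_K\theta=[\theta(K)].$$
We apply this to six fields.

| $K$ | $\mathcal L_K\theta$ | $\theta(K)$ |
|---|---|---|
| $\partial_\xi$ | $\beta$ | $0$ |
| $\partial_v$ | $\xi\,dv+2\xi\,dx$ | $\xi v+\kappa a$ |
| $\xi\partial_\xi$ | $\xi\beta$ | $0$ |
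| $\partial_x$ | $\xi g'dx-\frac\kappa2z^2dv$ | $\xi(g+2v)$ |
| $\partial_z$ | $\kappa(z^2-xz)\,dv$ | $0$ |
| $x\partial_x+v\partial_v+z\partial_z-2\xi\partial_\xi$ | $\xi(xg'-g)\,dx+4\kappa a\,dv$ | $v(\xi v+\kappa a)+x\xi(g+2v)$ |

In view of (F7), these six identities say that $\int_\gamma$ satisfies (F1)–(F6). By the uniqueness noted above, $\int_\gamma=Y$ on $W$. ∎

### Solving the equations on an open set

Take $g_0=401x$, so that $\omega=20$, and take $\kappa_0=1$. Define $\mathbf Y_0$ by
$$q^-=(2,-401,0,0),\qquad q^+=(4,-802,0,1),$$
$$Y(z\,dv)=1,\qquad Y(\xi x^jdx)=0\quad(0\le j\le3),$$
and by (F1)–(F6). Then (F7) holds. The functions $a,a_x,a_z$ vanish at $q^\pm$, and
$$Y(\xi\,dv)=v^+,\qquad Y(z^2dv)=0,\qquad 4Y(a\,dv)=(v^+)^2 .$$

For $\mathbf Y$ near $\mathbf Y_0$, regard (F1)–(F7) for the triple $(\tau_h\mathbf Y,g,\kappa)$ as eight polynomial equations in the eight unknowns
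$$h=(h_x,h_v,h_z,h_\xi),\qquad c_1,\ c_2,\ c_3,\qquad \kappa .$$
We show that their Jacobian is invertible at $\mathbf Y=\mathbf Y_0$, $(h,g,\kappa)=(0,g_0,1)$.

Let $(h,\tilde g,\tilde\kappa)$ lie in its kernel. Translation in the direction $h$ varies $Y(\alpha)$ by $Y(\partial_h\alpha)$. All terms of the form $Y(\xi x^jdx)$ vanish at $\mathbf Y_0$. Linearizing the equations one at a time, we find the following.

1. (F3) gives $h_\xi Y(\beta)+h_vY(\xi\,dv)=v^+h_v=0$. So $h_v=0$.
2. (F2) gives $h_\xi([v]+2[x])=h_\xi[v]$. Since $[x]=2$, we get $h_\xi=0$.
3. (F4) gives $0=\frac12\tilde\kappa\,Y(z^2dv)+h_zY(z\,dv)=h_z$.
4. (F5) gives $-h_xY(z\,dv)=0$. So $h_x=0$, and hence $h=0$.
5. (F7) gives $\tilde g(2)=\tilde g(4)=0$. So $\tilde g=\varepsilon x(x-2)(x-4)$ for some $\varepsilon$.
6. (F1) gives $0=Y(\tilde g\,dx)=\int_2^4\tilde g\,dx=-4\varepsilon$. So $\tilde g=0$.
7. (F6) gives $0=4\tilde\kappa\,Y(a\,dv)=\tilde\kappa\,(v^+)^2$. So $\tilde\kappa=0$.

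The kernel is therefore trivial. By the implicit function theorem, for every $\mathbf Y$ near $\mathbf Y_0$ there is $(h,g,\kappa)$ near $(0,g_0,1)$ such that $(\tau_h\mathbf Y,g,\kappa)$ satisfies (F1)–(F7).

The other hypotheses of Lemma 5 hold near the base point. Only attraction needs comment. With $w=v+(1+20i)x$, equation (2) reads
$$\dot w=(-1+20i)w-(g-g_0)(x).$$
Fix a disc $|w|<R$ containing both base points $(x^\pm,v^\pm)$. For $g$ close to $g_0$, we have $|(g-g_0)(x)|\le|w|/2$ on this disc. So all its nonzero points are attracted.

Lemma 5 gives $\tau_h\mathbf Y\in\mathcal S$, and hence $\mathbf Y\in\mathcal S$. Thus $\mathbf Y_0$ is an interior point of $\mathcal S$, and Theorem A follows. ∎

## 8. Consequences and limits

The abnormal set of $\mathbb G$ is invariant under dilations, so it contains a nonempty open cone. In particular, the conjecture fails in every neighbourhood of the identity. For any Carnot group $\mathbb H$, the abnormal set of $\mathbb G\times\mathbb H$ contains $\mathrm{Abn}(0)\times\mathbb H$. So there are Carnot counterexamples of every rank at least $4$.

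These results do not decide the conjecture for Carnot groups of step $3$ or $4$, or of rank $2$ or $3$. They also do not address the minimizing Sard conjecture, which concerns only length-minimizing singular curves.
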